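\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{tech}{Theorem}
\renewcommand{\thetech}{\Alph{tech}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\psc}{\mathcal{R}_{\mathrm{psc}}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\let\epsi\varepsilon

\title{Spaces of complete metrics of positive scalar curvature on open $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

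\begin{document}
\maketitle

\begin{abstract}
On an orientable $3$-manifold, the space of complete Riemannian metrics of uniformly positive scalar curvature is empty or contractible, and so is its subspace of metrics of bounded geometry. When the former is nonempty, the space of all complete metrics of positive scalar curvature is path-connected. These results strengthen a theorem of Bessi\`eres, Besson, Maillot and Marques, and extend a theorem of Bamler and Kleiner to open manifolds. The proofs use $\mu$-bubbles to cut the manifold into pieces on which the conformal Laplacian is positive.
\end{abstract}

\section{Introduction}

\subsection{Earlier results}

Once a manifold is known to carry a complete metric of positive scalar curvature, one would like to know the homotopy type of the space of all such metrics. For closed orientable $3$-manifolds there is a full answer. By Perelman's work~\cite{Per}, the space is nonempty exactly for connected sums of spherical space forms and copies of $S^2\times S^1$. Marques~\cite{Mar} showed that it is then path-connected modulo diffeomorphisms, and Ricci flow through singularities later gave the definitive statement.

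\begin{theo}[Bamler--Kleiner~\cite{BK}]\label{thm:BK}
The space of metrics of positive scalar curvature on a closed, connected, orientable $3$-manifold is empty or contractible.
\end{theo}

On an open manifold there are several spaces to consider. Throughout, manifolds are smooth and orientable, and $M$ is a connected $3$-manifold without boundary. We write $R_g$ for the scalar curvature of $g$, and
\[
\cR_1(M)\subset\cR_+(M)\subset\psc(M)
\]
for the spaces of \emph{complete} metrics satisfying $R_g\ge1$, $\inf R_g>0$ and $R_g>0$ respectively. A superscript $bg$ denotes the subspace of metrics of \emph{bounded geometry}, that is, with bounded sectional curvature and positive injectivity radius. All these spaces carry the $C^\infty_{loc}$ topology.

The existence problem is solved. Bessi\`eres, Besson and Maillot~\cite{BBM} treated $\cR_+^{bg}(M)$. Gromov~\cite[\S3.10.2]{Gro} and Wang~\cite{Wan} showed that if $\cR_+(M)\neq\emptyset$, then $M$ is a connected sum of spherical space forms and copies of $S^2\times S^1$ along a locally finite graph. A recent preprint of You and Zhang~\cite{YZ} settles the case of $\psc(M)$, where the only essentially new summand is $S^1\times\RR^2$.

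About the topology of these spaces, the strongest general result that we know of is the following.

\begin{theo}[Bessi\`eres--Besson--Maillot--Marques~\cite{BBMM}]\label{thm:BBMM}
The quotients $\cR_1^{bg}(M)/\Diff(M)$ and $\cR_+^{bg}(M)/\Diff(M)$ are empty or path-connected.
\end{theo}

\subsection{Main results}

Our first theorem dispenses with the quotient and with the bound on the geometry, and determines the whole homotopy type.

\begin{theo}\label{thm:main}
Each of the spaces $\cR_1(M)$, $\cR_+(M)$, $\cR_1^{bg}(M)$ and $\cR_+^{bg}(M)$ is empty or contractible.
\end{theo}

For path-connectedness, the uniform lower bound on the scalar curvature can be dropped as well.

\begin{theo}\label{thm:main2}
If $\cR_+(M)\ne\emptyset$, then $\psc(M)$ is path-connected.
\end{theo}

The hypothesis concerns only the topology of $M$, and it holds for every manifold to which Theorem~\ref{thm:BBMM} applies. The scalar curvature of the metrics to be connected may decay arbitrarily fast.

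\begin{rem}
It is natural to conjecture that $\psc(M)$ is always empty or contractible. We do not prove this. The higher homotopy groups of $\psc(M)$ remain undetermined, and so does its path-connectedness when $M$ has a summand $S^1\times\RR^2$. See also Remark~\ref{rem:why}.
\end{rem}

\subsection{Outline of the proof}

We fix a model metric $\bar g$ and deform the given metrics so that they agree with $\bar g$ on larger and larger compact sets. As in~\cite{BBMM}, infinitely many such deformations can be concatenated in the $C^\infty_{loc}$ topology. The difficulty lies in a single step, since the Ricci flow with surgery used in~\cite{BBMM} requires bounded geometry.

During each step we relax the condition $R>0$ to positivity of the conformal Laplacian, which we call \emph{coercivity}. Coercive pieces can be glued with no condition on the mean curvature. The main geometric observation is that a minimising $\mu$-bubble leaves coercive regions on \emph{both} of its sides. When the scalar curvature is uniformly positive, such bubbles enclose any compact set, and the enclosed region can be deformed by the theorem of Carlotto and Li~\cite{CL2}, the version of Theorem~\ref{thm:BK} with boundary. Bubbles jump when the metric varies, but they are nested, and this is enough for a selection argument.

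Without a uniform bound we have no control on the position of the bubbles. We then work equivariantly in the universal cover, and tube the resulting spheres together until they form a prescribed sphere.

\subsection{The two deformation theorems}

A \emph{domain} is a closed subset which is a smooth submanifold of codimension $0$. It may be disconnected or empty. We write $W-C$ for the closure of $W\setminus C$. Following~\cite{BBMM}, we call an embedded sphere \emph{straight} if it is a cross-section of an open set isometric to a round cylinder.

\begin{defi}
Let $\bar g$ be a metric of positive scalar curvature on $M$. A \emph{block} is a compact domain whose boundary components are straight spheres for $\bar g$.
\end{defi}

A \emph{family} is a continuous map from a separable metrisable space. A property holds \emph{near} a set if it holds on a neighbourhood that does not depend on the parameters.

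\begin{defi}
A homotopy $(g_{p,t})_{p\in P,\,t\in[0,1]}$ in $\psc(M)$ is \emph{tame} if
\begin{enumerate}[(i)]
\item locally in $p$ there is $c>0$ such that $R_{g_{p,t}}\ge c\,R_{g_{p,0}}$ for all $t$;
\item $g_{p,t}$ has bounded geometry whenever $g_{p,0}$ does.
\end{enumerate}
\end{defi}

In the next two statements $M$ is open and $C\subset\Int C'$ are blocks for $\bar g$.

\begin{tech}\label{thm:A}
Every family in $\cR_+(M)$ which equals $\bar g$ near $C$ is tamely homotopic, through metrics equal to $\bar g$ near $C$, to a family which equals $\bar g$ near $C'$.
\end{tech}

\begin{tech}\label{thm:B}
Every metric in $\psc(M)$ which equals $\bar g$ near $C$ can be connected in $\psc(M)$, through metrics equal to $\bar g$ near $C$, to a metric which equals $\bar g$ near $C'$.
\end{tech}

Sections~\ref{sec:coercive} and~\ref{sec:bubbles} deal with coercive metrics and $\mu$-bubbles. Section~\ref{sec:back} turns coercive deformations into deformations of positive scalar curvature. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:A} and~\ref{sec:B}, and the main results follow in Section~\ref{sec:main}. Two appendices provide the model metric and the selection lemma.

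\section{Coercive metrics}\label{sec:coercive}

\subsection{Definition and first properties}

Let $(W,g)$ be a Riemannian $3$-manifold with compact, possibly empty, boundary. Let $\nu$ be the outward normal and $H$ the mean curvature of $\partial W$, normalised so that $H=2$ for the Euclidean unit ball. Set $L=L_g=-8\Delta+R$. A \emph{core} is a compact domain $D\subset W$ containing a neighbourhood of $\partial W$. For $u\in H^1(D)$ put
\[
Q_g(u)=\int_D\big(8|du|^2+Ru^2\big)+2\int_{\partial W}Hu^2 .
\]

\begin{defi}
The metric $g$ is \emph{coercive} on $W$ if there is a core $D$ such that $R>0$ on $W-D$ and $Q_g$ is positive definite on $H^1(D)$. A finite union $\Sigma$ of disjoint spheres in $\Int W$ \emph{cuts} $g$ if $g$ is coercive on the manifold $W|\Sigma$ obtained by splitting $W$ along $\Sigma$.
\end{defi}

For compact $W$, this is positivity of the relative Yamabe constant, which also plays a role in~\cite{BK}. We will use the following facts freely.
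\begin{enumerate}[(1)]
\item If one core works, so does any larger one, and $Q_g$ dominates a multiple of the squared $H^1$ norm. Hence coercivity survives small compactly supported perturbations of $g$, and small perturbations of the position of $\partial W$.
\item Coercivity is invariant under compactly supported diffeomorphisms and conformal changes, since $Q_{w^4g}(u)=Q_g(wu)$ for a large enough core.
\item If $\Sigma$ cuts $g$, then so does any union of its components, and in particular $g$ is coercive on $W$. Indeed, the boundary terms on the two sides of a sphere cancel.
\item If $R>0$ and $H\ge0$, then $g$ is coercive.
\end{enumerate}

On $\partial D$ set $Bw=4\partial_\nu w+Hw$, where $H$ is replaced by $0$ on $\partial D\setminus\partial W$. Integration by parts gives
\[
Q_g(wu)=\int_D\big(8w^2|du|^2+u^2\,wLw\big)+2\int_{\partial D}u^2\,wBw .
\]
So $Q_g$ is positive definite as soon as some $w>0$ satisfies $Lw>0$ and $Bw>0$. Conversely, if $Q_g$ is positive definite, then the problem
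\begin{equation}\label{eq:w}
Lw=1\ \text{ on }D,\qquad Bw=1\ \text{ on }\partial D
\end{equation}
has a unique solution. Testing against its negative part shows that $w\geq 0$, and the equations then exclude zeros.

\begin{lem}\label{lem:balls}
Let $g$ be coercive on $W$ and let $x_1,\dots,x_m$ be distinct interior points. For small $\rho$, the union of the spheres $\partial B(x_i,\rho)$ cuts $g$. The bound on $\rho$ is uniform on compact sets of configurations.
\end{lem}

\begin{proof}
The metric is coercive on the balls, because after rescaling they converge to the Euclidean unit ball. For the complement, take a core containing the points in its interior, let $w$ solve~\eqref{eq:w}, and let $d_i$ be the distance to $x_i$. We have $L(d_i^{-1})=O(d_i^{-1})$ and $L(-d_i)=16d_i^{-1}+O(d_i)$. Hence $L(d_i^{-1}-bd_i)\ge0$ near $x_i$ for a large constant $b$. Fix $a>\max w$ and a cutoff function $\chi$ with small support, equal to $1$ near $0$, and put
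\[
w_\rho=w+a\rho\sum_i\chi(d_i)\,(d_i^{-1}-bd_i).
\]
For small $\rho$ we have $w_\rho>0$ and $Lw_\rho>0$. On $\partial B(x_i,\rho)$, viewed as boundary of the complement, $Bw_\rho=2(a-w)/\rho+O(1)>0$.
\end{proof}

\subsection{Prescribing the metric near a sphere}

The estimate in the next proof is of a kind used by Akutagawa and Botvinnik~\cite{AB}.

\begin{lem}\label{lem:normal}
Let $\Sigma$ be either $\partial W$ or a closed surface in $\Int W$, and assume that its components are spheres. Let $g_*$ be a metric on a neighbourhood $N$ of $\Sigma$. Let $(g_s)$ be a compact family of metrics which agree outside a compact set and are coercive on $W|\Sigma$ (that is, on $W$ if $\Sigma=\partial W$). Then there is a homotopy $(g_{s,\tau})$ of such metrics, starting at $(g_s)$ and supported in $N$, with $g_{s,1}=g_*$ near $\Sigma$. It is constant in $\tau$ for every $s$ such that $g_s=g_*$ on $N$.
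\end{lem}

\begin{proof}
Use collar coordinates $(x,r)$ in $N$, and a cutoff function $\chi(r)$ equal to $1$ near $0$. Let $\mu_s$ be the Beltrami coefficient of $g_s|_\Sigma$ with respect to $g_*|_\Sigma$. Let $f_{s,\tau}$ be the diffeomorphism of $\Sigma$ with coefficient $\tau\mu_s$ which fixes three given points of each component. It is smooth in $(x,\tau)$ and depends continuously on $s$ (see~\cite{AhB,ES}). Push $g_s$ forward by $(x,r)\mapsto(f_{s,\tau\chi(r)}(x),r)$, and then deform conformally in $N$. This makes $g_s$ and $g_*$ induce the same metric on $\Sigma$.

Next, let $n_\tau$ be the linear path from the unit normal of $g_s$ to that of $g_*$. Pushing forward by the flow of $\chi(r)\,r\,\dot n_\tau/dr(n_\tau)$ makes the normals agree. Now $g_s=g_*$ at every point of $\Sigma$.

Finally write $g=g_s$ and consider $g+k$, where $k=\tau\chi(r/\epsi)(g_*-g)$. Then $k=O(\epsi)$ and $\nabla k=O(1)$. The scalar curvature is quasilinear in the metric, so
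\[
R_{g+k}\,dV_{g+k}=(R_g+\dv X+F)\,dV_g,\qquad |X|\le c|\nabla k|,\quad |F|\le c(|k|+|\nabla k|^2),
\]
with $X=\dv k-d\tr k$ at points where $k=0$. On either side of $\Sigma$ this gives
\[
\langle X,\nu\rangle=-\tr_\Sigma\nabla_\nu k=-2(H_{g+k}-H_g).
\]
The boundary terms therefore cancel when we integrate $u^2\dv X$ by parts, and
\[
|Q_{g+k}(u)-Q_g(u)|\le c\int_{\supp k}\big(\epsi|du|^2+|u||du|+u^2\big)\le c'\sqrt\epsi\,\|u\|_{H^1}^2 .
\]
Here we used $\int_{\supp k}u^2\le c\,\epsi\|u\|^2_{H^1}$. For small $\epsi$, coercivity is preserved for all $s$ and $\tau$. None of the steps changes $g_s$ if $g_s=g_*$ on $N$.
\end{proof}

\begin{rem}\label{rem:normal}
Suppose that for one value of $s$ the metric on $W|\Sigma$ is cut by a further sphere, disjoint from $N$. For small $\epsi$, the proof preserves this property too.
\end{rem}

\subsection{Compact manifolds with spherical boundary}

\begin{theo}[Carlotto--Li, {\cite[Theorem 1.1]{CL1}, \cite[Theorem 1.1]{CL2}}]\label{thm:CL}
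Let $W$ be a compact, connected $3$-manifold with nonempty boundary. The space of metrics on $W$ with $R>0$ and $H>0$ is nonempty if and only if $W$ is a connected sum of handlebodies (of genus $\geq0$), spherical space forms and copies of $S^2\times S^1$. In that case it is contractible.
\end{theo}

\begin{prop}\label{prop:fill}
Let $W$ be a compact domain bounded by spheres in the open manifold $M$, and suppose that $W$ carries a coercive metric.
\begin{enumerate}[(i)]
\item Let $g_*$ be a metric on $W$ and $j\ge0$. Every family of coercive metrics equal to $g_*$ near $\partial W$ and parametrised by $S^{j-1}$ extends to such a family parametrised by $D^j$. (Here $S^{-1}=\emptyset$.)
\item Every compact domain in $W$ bounded by spheres carries a coercive metric.
\end{enumerate}
\end{prop}

\begin{proof}
For coercive $g$, let $w_g$ solve~\eqref{eq:w} with $D=W$. The homotopy $(1-\tau+\tau w_g)^4g$ deforms the space of coercive metrics into its subspace $\{R>0,\ H>0\}$. By Theorem~\ref{thm:CL}, applied to each component, the space of coercive metrics is contractible. For (i), extend the family in this space and apply Lemma~\ref{lem:normal}. Part (ii) follows from the first half of Theorem~\ref{thm:CL} and the uniqueness of the prime decomposition.
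\end{proof}

\section{$\mu$-bubbles}\label{sec:bubbles}

Let $(X,g)$ be a Riemannian $3$-manifold without boundary.

\begin{defi}
A \emph{profile} is a smooth function $\varphi$ on $X$ such that $\pm\pi/2$ are regular values, the \emph{band} $\{|\varphi|\le\pi/2\}$ is compact, and on the band
\[
2|d\varphi|<R\cos^2\varphi+\tfrac32\sin^2\varphi .
\]
\end{defi}

In the interior of the band, the function $h=\tan\varphi$ then satisfies
\begin{equation}\label{eq:h}
R+\tfrac32h^2-2|dh|>0 .
\end{equation}
Consider the sets $E$ of finite perimeter which contain a neighbourhood of $\{\varphi\ge\pi/2\}$ and miss a neighbourhood of $\{\varphi\le-\pi/2\}$. A \emph{bubble} for $\varphi$ is a minimiser, among these sets, of Gromov's functional~\cite{Gro}
\[
\Per(E)-\int\big(1_E-1_{\{\varphi\ge0\}}\big)\,h .
\]

We recall some standard facts; see~\cite{Zhu} and~\cite[Section 3]{ChL}. Bubbles exist, and they are domains whose compact boundary has mean curvature $h$. The second variation, applied to a constant function on a component $\Sigma$ of $\partial E$, gives
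\[
4\pi\chi(\Sigma)\ge\int_\Sigma\big(R+\tfrac32h^2-2|dh|\big)>0,
\]
so $\partial E$ is a union of spheres. Note also that $X-E$ is a bubble for $-\varphi$.

We also need compactness. Suppose that $(g_i,\varphi_i)\to(g,\varphi)$ in $C^\infty_{loc}$, that $\varphi$ is a profile for $g$, and that the bands stay in a compact set. Then $\varphi_i$ is a profile for large $i$, and \emph{any sequence of bubbles $E_i$ for $(g_i,\varphi_i)$ subconverges smoothly to a bubble for $(g,\varphi)$}. Indeed, the barrier argument in the existence proof keeps $\partial E_i$ out of collars of the boundary of the band in which $|h_i|$ exceeds the absolute value of the mean curvature of the level sets. These collars have uniform size. Hence the $E_i$ are uniformly almost minimising, and the compactness and regularity theorems for such sets~\cite[Part III]{Mag} apply, followed by Schauder estimates.

\begin{lem}\label{lem:disjoint}
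Let $E,E'$ be bubbles for profiles $\varphi,\varphi'$ with $\varphi+\varphi'<0$. Then $E\cap E'=\emptyset$.
\end{lem}

\begin{proof}
The set $E\cap E'$ is compact and interior to both bands, and $h+h'<0$ on it. Compare $E$ with $E\setminus E'$, and $E'$ with $E'\setminus E$. Since
\[
\Per(E\setminus E')+\Per(E'\setminus E)\le\Per(E)+\Per(E'),
\]
we get $\int_{E\cap E'}(h+h')\ge0$. Thus the interiors are disjoint. At a point where the boundaries touch, the sum $h+h'$ of the mean curvatures would be nonnegative.
\end{proof}

The next proposition is the basis of both deformation theorems. It uses minimality, rather than stability, and requires exactly the same inequality~\eqref{eq:h}.

\begin{prop}\label{prop:cut}
Let a group $\Gamma$ act freely and properly on $X$ by orientation-preserving isometries. Let $(\varphi_j,E_j)_{j\in J}$ be an equivariant collection of profiles and bubbles, where $\Gamma$ acts freely on $J$ with finitely many orbits. Assume that $\varphi_i+\varphi_j<0$ for $i\ne j$, and that $R>0$ on $W=X\setminus\bigcup_j\Int E_j$. Then $g$ is coercive on $W/\Gamma$.
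\end{prop}

\begin{proof}
The $E_j$ are disjoint and locally finite, so $W$ is a domain with boundary $\bigcup_j\partial E_j$. Let $f\ge0$ be a Lipschitz function on $W$ with compact support in $\{\varphi_j>-\pi/2\}$. For almost every $t>0$, put $F=\{f>t\}$ and compare $E_j$ with $E_j\cup F$. This gives
\[
\mathrm{Area}(F\cap\partial E_j)-\mathrm{Area}\big(F\cap(\partial W\setminus\partial E_j)\big)\le\Per(F;\Int W)-\int_F\tan\varphi_j .
\]
Integrating in $t$ and using the coarea formula, we obtain
\begin{equation}\label{eq:trace}
\int_{\partial E_j}f-\int_{\partial W\setminus\partial E_j}f\le\int_W\big(|df|-f\tan\varphi_j\big).
\end{equation}

The functions $\eta_j=\tan\max(\varphi_j,0)$ are Lipschitz and compactly supported on $W$, and at each point at most one of them is nonzero. Their sum $\eta$ descends to $W/\Gamma$. Let $D$ be a core of $W/\Gamma$ containing a neighbourhood of its support, and let $u\in C^\infty(D)$. Apply~\eqref{eq:trace} to $f=\eta_ju^2$ and sum over one index $j$ in each orbit:
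\[
\int_{\partial W/\Gamma}b\,u^2\le\int_D\big(|d(\eta u^2)|-\eta^2u^2\big),\qquad\text{where }\ b=\eta_i-\sum_{j\ne i}\eta_j\ \text{ on }\partial E_i .
\]
Since $\varphi_j<-\varphi_i$, we have $b\ge\tan\varphi_i=-H$ on $\partial E_i$, where $H$ is the mean curvature of $\partial W$. Therefore
\begin{align*}
Q_g(u)&\ge\int_D\Big(8|du|^2-4\eta|u||du|+\big(R+2\eta^2-2|d\eta|\big)u^2\Big)\\
&\ge\int_D\big(R+\tfrac32\eta^2-2|d\eta|\big)u^2 .
\end{align*}
The last weight is positive almost everywhere, by~\eqref{eq:h} where $\eta>0$ and because $R>0$ elsewhere.
\end{proof}

\begin{rem}\label{rem:cut}
The boundary estimate involves only the values of $u$ on the bands. So the conclusion persists if we remove from $W/\Gamma$ a compact domain with totally geodesic boundary which is disjoint from their images.
\end{rem}

\section{From coercive metrics to positive scalar curvature}\label{sec:back}

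In this section $M$ is open, and $C\subset C'$ are blocks for $\bar g$ such that each component of $\partial C$ lies either in $\Int C'$ or in $\partial C'$.

\begin{prop}\label{prop:back}
Let $(g_p)_{p\in P}$ be either a family in $\cR_+(M)$ or a single metric in $\psc(M)$. Let $(\gamma_{p,t})_{t\in[0,1]}$ be a family of metrics such that
\begin{enumerate}[(a)]
\item $\gamma_{p,0}=g_p$, and locally in $p$ there is a compact set outside which $\gamma_{p,t}=g_p$ for all $t$;
\item $\gamma_{p,t}$ equals $\bar g$ on $C$ and is coercive on $M-C$;
\item $\gamma_{p,1}$ equals $\bar g$ on $C'$ and is coercive on $M-C'$.
\end{enumerate}
Let $K\subset\Int C$ and $K'\subset\Int C'$ be compact. Then $(g_p)$ is tamely homotopic, through metrics equal to $\bar g$ near $K$, to a family equal to $\bar g$ near $K'$.
\end{prop}

\begin{proof}
Write $q=(p,t)$. Call a family of smooth functions $u_q$ \emph{admissible} if, locally in $q$, there is $c>0$ with
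\[
c\le u_q\le c^{-1},\qquad L_{\gamma_q}u_q\ge c\,R_{g_p},
\]
and if $\nabla u_q$ and $\nabla^2u_q$ are bounded whenever $g_p$ has bounded geometry. The metric $u_q^4\gamma_q$ is then complete, with scalar curvature at least $c^6R_{g_p}$. It has bounded geometry if $g_p$ does: its curvature is bounded and it is bi-Lipschitz to $g_p$, so its injectivity radius is positive by~\cite{CGT}. Admissibility is a convex condition. By partitions of unity, it is therefore enough to construct admissible families locally in $q$.

\medskip\noindent\emph{Step 1. A Lipschitz minorant of the scalar curvature.}
The function
\[
V_p^0(x)=\inf_y\big(\min(1,R_{g_p}(y))+d_{g_p}(x,y)\big)
\]
is positive and $1$-Lipschitz. By completeness it is continuous in $(p,x)$. Fix a locally finite partition of unity $(\theta_i)_{i\ge1}$ on $M$, with compact supports in charts. Let $V^i_p$ be a mollification of $V_p^0$ in the $i$-th chart, at a scale which depends continuously on $p$ and is so small that on $\supp\theta_i$
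\[
|dV_p^i|\le2,\qquad|V_p^i-V_p^0|\le\tfrac12V_p^0,\qquad|V_p^i-V_p^0|\,|d\theta_i|\le2^{-i}.
\]
Then $V_p=\frac12\sum_i\theta_iV_p^i$ is a family of smooth functions with $0<V_p\le\min(1,R_{g_p})$ and $|dV_p|\le2$. Moreover $\inf V_p>0$ if $g_p\in\cR_+(M)$.

\medskip\noindent\emph{Step 2. Admissible families exist.}
We work near a given parameter. Choose a compact domain $D$, with $C\subset \Int D$, such that $\gamma_q=g_p$ on $M-D$ and $D-C$ is a core for the coercivity in (b). Let $\xi:M\to[0,1]$ have compact support and equal $1$ on $D$. Set
\[
U_q=\xi R_{\gamma_q}+(1-\xi)V_p\le R_{\gamma_q},\qquad\cE_q(v)=\int_M\big(8|dv|^2+U_qv^2\big)\,dV_{\gamma_q}.
\]
The form $\cE_q$ controls the $H^1$ norm on each compact set, locally uniformly in $q$. So the functions $v\in H^1_{loc}$ with $\cE_q(v)<\infty$ form a Hilbert space. For $0\le f\in C_c^\infty(M)$, let $v=G_qf$ represent the functional $\psi\mapsto\int f\psi$ in this space. Then $-8\Delta v+U_qv=f$. Testing against the negative part of $v$, and then against $(v-m)_+$, gives
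\[
0\le v\le m:=\max_{D\cup\supp f}v .
\]
In particular $Lv\ge f$. Outside a compact set we have $8\Delta v=V_pv$. If $g_p$ has bounded geometry, then it has uniform $C^{1,\alpha}$ bounds in harmonic charts of uniform size, and Schauder estimates bound $\nabla v$ and $\nabla^2v$.

We claim that $G_qf$ is continuous in $q$. For a single metric $g_p$, the Hilbert space does not depend on $q$ and its inner product varies continuously, so this follows from elliptic regularity. In the other case, let $q_i\to q$. The energies of the $G_{q_i}f$ are bounded, so a subsequence converges in $C^\infty_{loc}$ to a solution $v$ of the equation for $q$. By Fatou's lemma, $v$ has finite energy. Outside a compact set $U_q$ lies between two positive constants. Hence the Hilbert space is $H^1(M,\gamma_q)$, in which $C_c^\infty$ is dense by completeness. It follows that $v=G_qf$, which proves the claim.

Now choose $f$ with $f+R_{\gamma_q}>0$ on $D$. Then $u'_q=1+G_qf$ is admissible.

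\medskip\noindent\emph{Step 3. Long collars.}
Choose thin, disjoint product collars of the components of $\partial C$ inside $C$, and let $C^-$ be $C$ with these collars removed. The collars can be lengthened by replacing $dr^2$ with $(1+s\beta(r))^2dr^2$, where $\beta$ is a bump function. This does not change the scalar curvature.

\emph{There is a number $\Lambda$, depending only on $(C^-,\bar g)$, with the following property: if every collar is given length at least $\Lambda$, then there is an admissible family equal to $1$ on $C^-$.}

To see this, let $C^\infty$ be $C^-$ with half-infinite cylinders attached, and let $r$ be the distance to $C^-$. Define $w=1$ on $C^-$. On a cylinder of radius $a$ define $w=\exp(-\int_0^r\kappa)$, where $\kappa$ is smooth and nondecreasing, vanishes for $r\le1$, and equals $1/(2a)$ for $r\ge2$. Then $w\in H^1(C^\infty)$, and $f_0=Lw$ is nonnegative and supported in $\{r\le2\}$.

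Regard $f_0$ as a function on $M$, and put $v=G_qf_0$. By coercivity on $M-C$,
\[
\int_C\big(8|dv|^2+Rv^2\big)\le\cE_q(v)=\int f_0v .
\]
This bounds $\|v\|_{H^1(C)}$ independently of the lengths and of the metric outside $C$. As the lengths tend to infinity, any limit of such functions is a solution of $Lv=f_0$ in $H^1(C^\infty)$, hence equals $w$. Thus, for large $\Lambda$, the function $G_qf_0$ is as $C^2$-close to $1$ on $\{r\le1\}$ as we wish.

Fix a cutoff function $\chi$ equal to $1$ on $C^-$ and supported in $\{r<1\}$, and put
\[
u_q=\chi+(1-\chi)(G_qf_0+\delta u_q'),
\]
with $\delta>0$ small, chosen locally in $q$. On $\{r\le1\}$ this function is $C^2$-close to $1$, so $Lu_q>0$ there. Elsewhere $u_q\geq\delta$ and $Lu_q\ge\delta Lu_q'$. Hence $u_q$ is admissible.

\medskip\noindent\emph{Step 4. The homotopy.}
Choose collars inside $C'$ for the components of $\partial C'$ as well, keeping the previous ones for the components shared with $\partial C$. Take all collars disjoint and so thin that $K\subset\Int C^-$, $K'\subset\Int C'^-$ and $C^-\subset C'^-$.

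Lengthen the collars of $\partial C$ to length at least $\Lambda$ in all the metrics $\gamma_{p,t}$. Let $\Lambda'$ be the number given by Step~3 for $C'$ with the resulting metric. Prolong the family $\gamma_{p,t}$ beyond $t=1$ by lengthening the collars of $\partial C'$ to length at least $\Lambda'$. By (c), the metrics remain coercive on $M-C$. Step~3 gives an admissible family $u_{p,t}$ equal to $1$ on $C^-$. For the final metrics it also gives an admissible family $u''_p$ equal to $1$ on $C'^-$.

The required homotopy is the following concatenation. Lengthen the collars of $\partial C$ in $g_p$. Move the conformal factor linearly from $1$ to $u_{p,0}$. Follow the metrics $u_{p,t}^4\gamma_{p,t}$ to the end. Move the factor linearly to $u_p''$. Finally, restore the lengths of those collars of $\partial C$ which lie in $C'^-$.
\end{proof}

\begin{rem}\label{rem:why}
For families, uniform positivity was used in Step~2 to obtain the continuity of $G_qf$. We have no substitute for this argument for general families in $\psc(M)$, which is one reason why Theorem~\ref{thm:B} deals with a single metric.
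\end{rem}

\section{Deforming families: proof of Theorem~\ref{thm:A}}\label{sec:A}

Let $(g_p)_{p\in P}$ be the given family. Enlarge the blocks $C$ and $C'$ slightly, keeping $g_p=\bar g$ near $C$. It suffices to construct a family $\gamma_{p,t}$ as in Proposition~\ref{prop:back}. Fix $\chi:M\to[0,1]$ with compact support and equal to $1$ near $C'$.

\subsection{Reduction to a polyhedron}

Since $g_p$ is complete and $\inf R_{g_p}>0$, there is a smooth function $\varphi_p$, equal to $\pi$ on $\supp\chi$ and to $-\pi$ outside a compact set, such that
\begin{equation}\label{eq:slope}
2|d\varphi_p|_{g_p}<\min(1,R_{g_p}).
\end{equation}
The same function works for nearby parameters, and the conditions are convex. So we may assume that $(\varphi_p)$ is a family and that, locally in $p$, the supports of the $\varphi_p+\pi$ stay in a compact set.

Another partition of unity gives a family of functions $\xi_p:M\to[0,1]$, with supports locally in a compact set, and with the following property. For each point of $P$ there are a neighbourhood $O$ and a compact set $B_O\subset M$ such that $\supp(\varphi_p+\pi)\subset B_O\subset\{\xi_p=1\}$ for all $p\in O$. If $O$ is small enough, $p\in O$, and $(g,\varphi)$ is a convex combination of pairs $(g_{p'},\varphi_{p'})$ with $p'\in O$, then:
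\begin{itemize}
\item the segment from $g_p$ to $g_p+\xi_p(g-g_p)$ has positive scalar curvature;
\item the pair $(g,\varphi)$ satisfies~\eqref{eq:slope} on $B_O$.
\end{itemize}

As $P$ is separable and metrisable, the cover by such sets $O$ has a countable, star-finite, open star-refinement. Choose a point $p_i$ in each of its members. A subordinate partition of unity defines a map $\rho$ from $P$ to the nerve, which is a countable, locally finite simplicial complex. Let $Z=\rho(P)$. For $z\in Z$ with barycentric coordinates $z_i$, and for $p\in P$, put
\[
g_z=\sum_iz_ig_{p_i},\qquad\varphi_z=\sum_iz_i\varphi_{p_i},\qquad g_p'=g_p+\xi_p\,(g_{\rho(p)}-g_p).
\]
The segment from $g_p$ to $g'_p$ has positive scalar curvature and equals $\bar g$ near $C$. On $\{\varphi_z>-\pi\}$ the pair $(g_z,\varphi_z)$ satisfies~\eqref{eq:slope}, and $g_p'=g_z$ there when $z=\rho(p)$.

By Sard's theorem, $\varphi_z+\lambda$ is a profile for $g_z$ for almost every $\lambda\in(0,1)$. Call its bubbles \emph{$z$-bubbles of level $\lambda$}. Such a bubble $\Omega$ is compact, lies in $\{\varphi_z>-\pi\}$, and contains $\supp\chi$ in its interior. Let $\Omega'$ be a $z$-bubble of higher level. Lemma~\ref{lem:disjoint}, applied to $\Omega$ and $M-\Omega'$, gives $\Omega\subset\Int\Omega'$. Proposition~\ref{prop:cut} with trivial $\Gamma$, together with Remark~\ref{rem:cut}, shows that
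\begin{equation}\label{eq:three}
\begin{gathered}
g_z\text{ is coercive on }\Omega-C\text{ and on }\Omega'-\Omega,\\
g'_p\text{ is coercive on }M-\Omega\quad\text{if }z=\rho(p).
\end{gathered}
\end{equation}

\subsection{Choosing the deformation}

Let $Y$ be the space of continuous paths $k=(k_t)_{t\in[0,1]}$ of smooth symmetric $2$-tensors on $M$ with $k_0=0$. Set
\[
g^k_{z,t}=g_z+t\chi\,(\bar g-g_z)+k_t .
\]
Call a compact set $A\subset Y$ \emph{$z$-good} if there is a $z$-bubble $\Omega$ such that, as $k$ ranges over $A$:
\begin{enumerate}[(1)]
\item all the $k_t$ are supported in one compact subset of $\Int(\Omega-C)$, and all the $k_1$ in one compact subset of $\Int(\Omega-C')$;
\item each $g^k_{z,t}$ is a metric, coercive on $\Omega-C$, and $g^k_{z,1}$ is coercive on $\Omega-C'$.
\end{enumerate}
We check the hypotheses of the selection lemma, Lemma~\ref{lem:select}.

\medskip\noindent\emph{Unions.} By~\eqref{eq:three}, if $\Omega$ satisfies (1) and (2), then so does every $z$-bubble of higher level. Hence a finite union of $z$-good sets is $z$-good. Clearly so is a compact subset of a $z$-good set.

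\medskip\noindent\emph{Openness.} Let $A$ be $z$-good, with a bubble of level $\lambda$, and let $z_n\to z$. Choose $\lambda'\in(\lambda,1)$ such that $\varphi_z+\lambda'$ is a profile. Along a subsequence, $z_n$-bubbles $\Omega_n$ of level $\lambda'$ converge smoothly to a $z$-bubble of level $\lambda'$. This limit satisfies (1) and (2). As $A$ is compact, these conditions hold for $(z_n,\Omega_n)$ when $n$ is large. Thus $A$ is $z'$-good for all $z'$ near $z$.

\medskip\noindent\emph{Extension.} Consider a map $S^{j-1}\to Y$ whose image is $z$-good, with bubble $\Omega$. By~\eqref{eq:three} and Proposition~\ref{prop:fill}(ii), both $\Omega-C$ and $\Omega-C'$ carry coercive metrics. First extend the final metrics $g^k_{z,1}$ over $D^j$, using Proposition~\ref{prop:fill}(i) on $\Omega-C'$ with $g_*=g_z+\chi(\bar g-g_z)$. Prolonged by $\bar g$ on $C'$, these metrics are coercive on $\Omega-C$ and equal $g_z$ near its boundary.

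Together with the given paths and the constant metric $g_z$ at $t=0$, they form a family over $\partial(D^j\times[0,1])$. Extend it over $D^j\times[0,1]$, using Proposition~\ref{prop:fill}(i) on $\Omega-C$ with $g_*=g_z$. Subtracting $g_z+t\chi(\bar g-g_z)$ gives an extension $D^j\to Y$ with $z$-good image.

\medskip
Lemma~\ref{lem:select} now provides a continuous map $k:Z\to Y$ such that $\{k(z)\}$ is $z$-good for every $z$. Let $\gamma_{p,t}$ be the segment from $g_p$ to $g_p'$, followed by the path
\[
t\longmapsto g'_p+t\chi\,(\bar g-g_p')+k_t(\rho(p)).
\]
If $z=\rho(p)$ and $\Omega$ is a bubble associated with $\{k(z)\}$, then this path equals $g^{k(z)}_{z,t}$ on $\Omega$ and $g'_p$ on $M-\Omega$. So conditions (b) and (c) of Proposition~\ref{prop:back} follow from (1), (2) and~\eqref{eq:three}. Condition (a) holds because everything is supported in $\supp\xi_p$. This proves Theorem~\ref{thm:A}.\qed

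\section{Straightening spheres: proof of Theorem~\ref{thm:B}}\label{sec:B}

Let $X$ be a connected $3$-manifold without boundary. We say that two coercive metrics on $X$ are \emph{joined} if they are the ends of a path of coercive metrics which is constant outside a compact set. If $\Sigma$ cuts $g$ and $\Sigma'$ is isotopic to $\Sigma$, then by isotopy extension $g$ is joined to a metric cut by $\Sigma'$.

\subsection{Tubing}

\begin{lem}\label{lem:tube}
Suppose that $\Sigma$ cuts $g$. Let $\alpha$ be an embedded arc joining distinct components $\Sigma_1,\Sigma_2$ of $\Sigma$, and meeting $\Sigma$ only at its ends, transversally. Let $\Sigma'$ be obtained from $\Sigma$ by tubing $\Sigma_1$ to $\Sigma_2$ along $\alpha$. Then $g$ is joined to a metric cut by $\Sigma'$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:normal} we may assume that each component of $\Sigma$ has a neighbourhood isometric to a neighbourhood of the equator in the unit $3$-sphere. Let $W=X|\Sigma$. Attach round hemispheres $B_1,B_2$ to the two boundary components at which $\alpha$ ends. The resulting manifold $(\widehat W,\hat g)$ is coercive.

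We move the two balls inside $\widehat W$. First shrink them concentrically to a small radius $\rho$. The complement stays coercive, since it is the union of $W$ and two zones conformal to round cylinders. Then move the centre of the second ball along a prolongation of $\alpha$, to an interior point of $B_1$ other than its centre. For small $\rho$, the complement stays coercive by Lemma~\ref{lem:balls}. In the final position, $\partial B_1$ divides the complement into $W\cup B_2$ and a hemisphere minus two small balls. Both are coercive, the latter again by Lemma~\ref{lem:balls}.

A compactly supported isotopy realising this motion gives diffeomorphisms $\psi_t$ from $W$ onto these complements. The metrics $\psi_t^*\hat g$ are coercive and start at $g$. The last of them is cut by $S'=\psi_1^{-1}(\partial B_1)$, which is isotopic to the frontier of a regular neighbourhood of $\partial B_1\cup\alpha\cup\partial B_2$ in $W$.

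By Lemma~\ref{lem:normal} with $g_*=g$, and Remark~\ref{rem:normal}, we can make this path equal to $g$ near $\partial W$ while keeping these properties. It then descends to $X$, and joins $g$ to a metric cut by $\Sigma\cup S'$. Discarding $\Sigma_1$ and $\Sigma_2$ leaves a system isotopic to $\Sigma'$.
\end{proof}

\subsection{Cutting along a given sphere}

\begin{prop}\label{prop:sphere}
Let $g$ be a complete metric of positive scalar curvature on $X$, and let $S\subset X$ be an embedded sphere. Then $g$ is joined to a metric cut by $S$.
\end{prop}

\begin{proof}
If $S$ is null-homotopic, then it bounds a ball by the Poincar\'e conjecture, and Lemma~\ref{lem:balls} applies. So assume that it is not.

Each lift of $S$ divides the universal cover $\widetilde X$ into two parts, and is nonzero in $H_2(\widetilde X)$. Let $T$ be the tree dual to these lifts. The group $\Gamma=\pi_1(X)$ acts simply transitively on its unoriented edges. For an oriented edge $e$, let $A_e\subset\widetilde X$ be the closed half into which $e$ points, and let $\bar e$ be the opposite edge.

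\medskip\noindent\emph{Step 1. Equivariant bubbles.}
Let $3\delta>0$ be a lower bound for the distance between distinct lifts of $S$. Choose smooth functions $r_e$ with $|dr_e|\le2$ which are within $\delta$ of the signed distance to $\partial A_e$, counted positively in $A_e$. Choose them equivariantly, with $r_{\bar e}=-r_e$. They are proper by completeness. If two distinct edges $e,e'$ point away from each other, then $A_e\cap A_{e'}=\emptyset$, and hence $r_e+r_{e'}<0$.

Let $\beta:\RR\to[0,1]$ be smooth, even and supported in $[-1,1]$, with $\beta(0)=1$. Take $\epsi>0$ such that $4\epsi<\min(R,\frac12)$ on $\{|r_e|\le1\}$, and solve
\[
\psi'=\epsi\beta+\tfrac14\sin^2\psi,\qquad\psi(0)=0 .
\]
The solution is odd and strictly increasing, with limits $\pm\pi$. The function $\varphi_e=\psi\circ r_e$ satisfies
\[
2|d\varphi_e|\le4\epsi\beta(r_e)+\sin^2\varphi_e<R\cos^2\varphi_e+\tfrac32\sin^2\varphi_e .
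\]
By Sard's theorem we can choose $\epsi$ so that $\pm\pi/2$ are regular values. Then $\varphi_e$ is a profile.

Choose bubbles $E_e$ equivariantly, with $E_{\bar e}=\widetilde X-E_e$. The symmetric difference of $E_e$ and $A_e$ is relatively compact. By Lemma~\ref{lem:disjoint},
\begin{equation}\label{eq:nested}
E_e\cap E_{e'}=\emptyset\quad\text{if $e,e'$ are distinct edges pointing away from each other.}
\end{equation}
In particular, the surfaces $\partial E_e$ belonging to distinct unoriented edges are disjoint. Their union is therefore the preimage $\widetilde\Sigma$ of a finite union $\Sigma\subset X$ of disjoint embedded spheres.

\medskip\noindent\emph{Step 2. The system $\Sigma$ cuts $g$.}
Given $x\notin\widetilde\Sigma$, give each edge of $T$ the orientation $e$ for which $x\in E_e$. The symmetric differences of $E_e$ and $A_e$ form a locally finite family, so all but finitely many edges point towards any fixed vertex. Following the orientations thus leads to a sink $v$. By~\eqref{eq:nested}, all edges point towards $v$. Call $v$ the \emph{label} of $x$.

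The closure of the set of points with label $v$ is
\[
W_v=\widetilde X\setminus\bigcup_{e\text{ leaving }v}\Int E_e .
\]
So $X|\Sigma$ is the disjoint union of the manifolds $W_v/\Gamma_v$, with one vertex $v$ in each orbit. Each of them is coercive by Proposition~\ref{prop:cut}.

\medskip\noindent\emph{Step 3. Reducing the number of spheres.}
We use Stallings' method of binding ties~\cite{Sta}. We have a system $\Sigma$ which cuts the metric, and an equivariant labelling of the components of $\widetilde X\setminus\widetilde\Sigma$ by vertices of $T$, such that:
\begin{itemize}
\item the labels on the two sides of each sphere of $\widetilde\Sigma$ are the ends of an edge;
\item the union $\Sigma_e$ of the spheres corresponding to an edge $e$, cooriented by $e$, is homologous to $\partial A_e$.
\end{itemize}
In this situation $\Sigma_e$ is nonempty, and it projects homeomorphically onto $\Sigma$.

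Suppose that $\Sigma$ is disconnected. In the tree dual to $\widetilde\Sigma$, take the reduced edge path which begins and ends with two distinct components of some $\Sigma_e$. Its image in $T$ uses an edge twice, so it backtracks somewhere. Hence some component of $\widetilde X\setminus\widetilde\Sigma$ has two boundary spheres in the same $\Sigma_{e'}$. They project to distinct components of $\Sigma$.

Join these two spheres by an arc in that component. By general position we may assume that its projection $\alpha$ is embedded. Apply Lemma~\ref{lem:tube} to $\alpha$, and give the inside of each lifted tube the label which is found at both of its ends. The two properties above still hold, and $\Sigma$ has one component fewer.

After finitely many steps $\Sigma$ is a single sphere, with a lift homologous to a lift of $S$. By the Hurewicz theorem it is homotopic to $S$. Laudenbach~\cite{Lau} proved that homotopic embedded spheres in a $3$-manifold without fake $3$-cells are isotopic, and there are no fake cells by Perelman's work. So $\Sigma$ is isotopic to $S$.
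\end{proof}

\subsection{End of the proof}

Let $g$ be as in Theorem~\ref{thm:B}. Let $C''$ be a block slightly larger than $C'$, with boundary spheres $S_1,\dots,S_m$. We first arrange, by induction on $i$, that $g=\bar g$ near $K_i=C\cup S_1\cup\dots\cup S_i$.

Suppose that this holds for some $i<m$, and put $S=S_{i+1}$. Let $B$ be a block which is a thin neighbourhood of $K_i$, so that $g=\bar g$ near $B$. Let $X$ be the component of $M-B$ containing $S$, with half-infinite cylinders attached to its boundary. By Proposition~\ref{prop:sphere} and Lemma~\ref{lem:normal}, the metric on $X$ is joined to one which is cut by $S$ and equals $\bar g$ near $S$.

This path has compact support, so it stays coercive if we truncate the cylinders far enough out. After lengthening a product collar of $\partial B$ in $M-B$, we can thus regard it as a path on $M$, equal to $\bar g$ on $B$ and coercive on $M-B$. Let $B'$ be the union of $B$ and a very thin product neighbourhood of $S$. The final metric equals $\bar g$ on $B'$ and is coercive on $M-B'$. Proposition~\ref{prop:back}, applied to $B\subset B'$ with $K=K_i$ and $K'=K_{i+1}$, completes the inductive step.

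Now $g=\bar g$ near $B\cup\partial C''$, where $B$ is a block slightly larger than $C$. Both $g$ and $\bar g$ are coercive on $C''-B$, so Proposition~\ref{prop:fill}(i) connects them there by a coercive path which is constant near the boundary. Extend this path by $\bar g$ on $B$, and by $g$ on $M-C''$, where $g$ is coercive. Proposition~\ref{prop:back}, applied to $B\subset C''$ with $K=C$ and $K'=C'$, proves Theorem~\ref{thm:B}.\qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:main2}}\label{sec:main}

If $M$ is closed, both theorems follow from Theorem~\ref{thm:BK}, because the map $g\mapsto\min(1,\min R_g)\,g$ retracts $\cR_+(M)$ onto $\cR_1(M)$.

Assume that $M$ is open. Let $P$ be one of the four spaces in Theorem~\ref{thm:main}, assumed nonempty, or a single point of $\psc(M)$ in the situation of Theorem~\ref{thm:main2}. Lemma~\ref{lem:model} gives a complete metric $\bar g$ with $R_{\bar g}\ge2$, of bounded geometry in the two cases where this is required, and an exhaustion by blocks $\emptyset=C_0\subset C_1\subset\cdots$.

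Apply Theorem~\ref{thm:A} or Theorem~\ref{thm:B} to $C_n\subset C_{n+1}$ during the time interval $[n,n+1]$, for $n=0,1,\dots$ in turn. We obtain a family $(g_{p,t})_{p\in P,\,t\ge0}$ with $g_{p,0}=p$, tame on bounded time intervals, such that
\[
g_{p,t}=\bar g\ \text{ on }C_n\quad\text{for }t\ge n .
\]
Setting $g_{p,\infty}=\bar g$ extends it continuously to $P\times[0,\infty]$. This proves Theorem~\ref{thm:main2}, and Theorem~\ref{thm:main} for $\cR_+(M)$ and $\cR_+^{bg}(M)$.

For $\cR_1(M)$ and $\cR_1^{bg}(M)$ we must restore the bound $R\ge1$. By tameness there is a continuous function $\sigma:P\times[0,\infty)\to(0,1]$ with $R_{g_{p,t}}\ge\sigma(p,t)$. It may tend to $0$ as $t\to\infty$, so we shrink only the part of $M$ on which the metric is not yet $\bar g$.

For $n\ge1$, choose a product collar $N_n$ of $\partial C_n$ inside $C_n\setminus C_{n-1}$, and write $\bar g=dr^2+\bar g|_{\partial C_n}$ on it. Let $\beta(r)$ increase outwards from $0$ to $1$. Let $\zeta(r)\ge0$ be compactly supported in the interior of the collar, with $\zeta=1$ near $\supp\beta'$. For $\lambda\in(0,1]$, let $\Phi_n^\lambda$ be the operation which multiplies a metric by $\lambda$ on $M-C_n$, leaves it unchanged on $C_n-N_n$, and replaces $\bar g$ on $N_n$ with
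\[
\lambda^{\beta(r)}\Big(\big(1+a_n|\log\lambda|\,\zeta(r)\big)^2dr^2+\bar g|_{\partial C_n}\Big).
\]
The metric in brackets is cylindrical, with scalar curvature at least $2$. If $s$ is its arclength parameter and $w=\lambda^{\beta/4}\le1$, then $|w_{ss}/w|\le c_n/a_n$ for $a_n\ge1$, with $c_n$ independent of $\lambda$. So for a large constant $a_n$, the new metric has $R\ge1$ on $N_n$. Let $\Phi_0^\lambda$ be multiplication by $\lambda$.

Choose continuous functions $\tau_n:[0,\infty)\to[0,1]$ supported in $[n,n+3]$, with $\tau_n=1$ on $[n+1,n+2]$ and $\tau_0=1$ on $[0,2]$. Apply to $g_{p,t}$ the operations $\Phi_n^{\lambda_n}$ with $\lambda_n=\sigma(p,t)^{\tau_n(t)}$, in decreasing order of $n$. Only those with $t-3<n\le t$ can be nontrivial, so this is well defined.

For each $t$ there is an $n$ with $\lambda_n=\sigma(p,t)$. The new metric has $R\ge1$ on the modified collars by construction, on the rest of $C_n$ because $g_{p,t}=\bar g$ there, and on the rest of $M-C_n$ by the choice of $\lambda_n$. Outside a compact set it is a constant multiple of $g_{p,t}$, so it belongs to $P$. It equals $\bar g$ on $C_m$ for $t\ge m+3$. Preceding this homotopy by the rescaling from $p$ to $\sigma(p,0)\,p$, we obtain a contraction of $P$.\qed

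\appendix

\section{Construction of the model metric}

\begin{lem}\label{lem:model}
Let $M$ be open, with $\cR_+(M)\ne\emptyset$. Then $M$ has a complete metric $\bar g$ with $R_{\bar g}\ge2$ and an exhaustion by blocks $C_n\subset\Int C_{n+1}$. If $\cR_+^{bg}(M)\ne\emptyset$, then $\bar g$ can be chosen of bounded geometry.
\end{lem}

\begin{proof}
By the theorem of Gromov and Wang quoted in the introduction, $M$ is a connected sum of closed manifolds of positive scalar curvature along a locally finite graph. By the Gromov--Lawson construction~\cite{GL} and scaling, each punctured summand has a metric with $R\ge4$ which is a round cylinder near each boundary component. Join corresponding boundary spheres by tubes $dr^2+a(r)^2g_{S^2}$ of length at least $1$, with $a$ monotone and so slowly varying that $R\ge2$. The result is complete.

When $\cR_+^{bg}(M)\neq\emptyset$, finitely many diffeomorphism types of summands suffice~\cite{BBM}, and a Gromov--Lawson sum of bounded geometry and uniformly positive scalar curvature is constructed in~\cite[Appendix A]{BBMM}. We rescale it so that $R\ge2$.

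In both cases a locally finite family of straight spheres divides $M$ into compact pieces. Finite unions of these pieces provide the blocks.
\end{proof}

\section{A selection lemma}

The following is a variant of Uspenskij's selection theorem~\cite{Usp}, and the proof follows his method.

\begin{lem}\label{lem:select}
Let $Z$ be a subspace of a countable, locally finite simplicial complex, and let $Y$ be a Hausdorff space. Suppose that for each $z\in Z$ certain compact subsets of $Y$, including $\emptyset$, are called $z$-good, and that:
\begin{enumerate}[(i)]
\item finite unions and compact subsets of $z$-good sets are $z$-good;
\item a $z$-good set is $z'$-good for all $z'$ near $z$;
\item for $j\ge0$, every map $S^{j-1}\to Y$ with $z$-good image extends to a map $D^j\to Y$ with $z$-good image.
\end{enumerate}
Then there is a continuous map $k:Z\to Y$ such that $\{k(z)\}$ is $z$-good for all $z$.
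\end{lem}

\begin{proof}
By (i), (iii) and induction on simplices, a map with $z$-good image defined on a finite complex extends, with $z$-good image, to the cone over that complex.

We construct locally finite closed covers $\cF_0,\cF_1,\dots$ of $Z$, whose interiors also cover $Z$, and regard all their members as distinct abstract vertices. For each $F\in\cF_n$ we construct a finite complex $T_F$, and we define a map $\sigma$ from the union of these complexes to $Y$, such that:
\begin{itemize}
\item $T_F$ is a cone with apex $F$, whose base contains $T_{F'}$ whenever $F'\in\cF_m$, $m<n$ and $F'\cap F\ne\emptyset$;
\item $\sigma(T_F)$ is $z$-good for all $z\in F$.
\end{itemize}

Suppose that this has been done for all $m<n$. For $z\in Z$, let $T_z$ be the union of the complexes $T_{F'}$ already constructed for which $z\in F'$. It is finite, and $\sigma(T_z)$ is $z$-good. Extend $\sigma|_{T_z}$ to the cone, with $z$-good image. Choose a neighbourhood $O_z$ of $z$ on which this image remains good, and which meets only those $F'$ that contain $z$. Let $\cF_n$ refine the cover $(O_z)$. For each $F\in\cF_n$, pick $z$ with $F\subset O_z$, let $T_F$ be the cone over $T_z$ with apex $F$, and define $\sigma$ on it by the chosen extension.

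The space $Z$ is a countable union of finite-dimensional separable metrisable spaces, hence a union of subspaces $Z_0,Z_1,\dots$ of dimension at most $0$. Each $Z_n$ is covered by a family of pairwise disjoint open subsets $V$ of $Z$, each contained in some $F_V\in\cF_n$. Let $(\theta_V)$ be a locally finite partition of unity subordinate to the union of these families.

For given $z$, the sets $F_V$ with $\theta_V(z)>0$ contain $z$ and belong to distinct covers. By the first property and induction, they span a simplex of $T_F$, where $F$ is the one of highest index. Therefore
\[
k(z)=\sigma\Big(\sum_V\theta_V(z)\,F_V\Big)
\]
is well defined and continuous, and $\{k(z)\}$ is $z$-good.
\end{proof}

\end{document}
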